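# Hereditary discrepancy and the determinant lower bound have no constant-factor approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that hereditary discrepancy is NP-hard to approximate within any constant factor, even for set systems. The previous hardness factor was 2. Unless NP has quasi-polynomial algorithms, neither the hereditary discrepancy of a matrix nor its determinant lower bound can be approximated within $(\log N)^{1-\varepsilon}$. For the determinant lower bound this exponent is optimal, and it answers a question of Nikolov. We also show that the $k^{O(k)}$-approximation of Anari and Vuong for the largest $k\times k$ minor is nearly optimal. One step of the proof resembles the anti-concentration principle of Ebrahimi, Straszak and Vishnoi.

## 1. Introduction

For a real matrix $A$, let $A_J$ be its restriction to the columns in $J$, and define

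$$\operatorname{disc}A=\min_{x\in\{\pm1\}^{\mathrm{cols}}}\|Ax\|_\infty,\qquad \operatorname{herdisc}A=\max_J\operatorname{disc}A_J,$$

$$\operatorname{maxdet}_kA=\max_{|I|=|J|=k}|\det A_{I,J}|,\qquad \operatorname{detlb}A=\max_k(\operatorname{maxdet}_kA)^{1/k}.$$

A set system is a $0/1$ matrix. Throughout, $N$ is the larger dimension of the input matrix.

### Previous results

**Hereditary discrepancy.** Nikolov, Talwar and Zhang [NTZ] gave the first polylogarithmic approximation. The best known ratio is $O(\log^{3/2}N)$, due to Matoušek, Nikolov and Talwar [NT, MNT]. The best known hardness factor is $2-\varepsilon$, due to Austrin, Guruswami and Håstad [AGH]. Whether a constant-factor approximation exists was open.

**The determinant lower bound.** Lovász, Spencer and Vesztergombi [LSV] proved $\operatorname{detlb}A\le2\operatorname{herdisc}A$. Improving on Matoušek [Ma], Jiang and Reis [JR] proved $\operatorname{herdisc}A\le O(\log N)\operatorname{detlb}A$. The best known approximation ratio for detlb is logarithmic [MNT]; see [BN, Chapter 7]. Nikolov [Ni] asked for a constant-factor approximation, and Anari and Vuong [AV] restated the question.

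**Largest minors.** Anari and Vuong [AV] approximate $\operatorname{maxdet}_k$ within $2^{O(k\log k)}$. The known hardness factor is $c^k$ for a fixed $c>1$ [DEFM]; see also the Label Cover reduction in [ÇM]. Jiang and Reis [JR] proposed a $2^{O(k)}$-approximation as a route to better algorithms for hereditary discrepancy.

### New results

Write $\mathrm{QP}=\mathrm{DTIME}(2^{\operatorname{polylog}n})$. All our reductions are deterministic, and they apply even to algorithms that only estimate the value.

**Theorem 1.** It is NP-hard to approximate herdisc or detlb of a $0/1$ matrix within any constant factor. Moreover, for every $\varepsilon>0$, unless $\mathrm{NP}\subseteq\mathrm{QP}$, no polynomial-time algorithm approximates

- **(a)** herdisc of an integer matrix within $(\log N)^{1-\varepsilon}$;
- **(b)** herdisc of a $0/1$ matrix within $(\log N)^{1/2-\varepsilon}$;
- **(c)** detlb of a $0/1$ matrix within $(\log N)^{1-\varepsilon}$.

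**Theorem 2.** For every constant $C$, it is NP-hard to approximate $\operatorname{maxdet}_k$ within $C^k$, where $k$ is part of the input. For every $\varepsilon>0$, unless $\mathrm{NP}\subseteq\mathrm{QP}$, it cannot be approximated in polynomial time within $2^{k(\log k)^{1-\varepsilon}}$.

Theorems 1(c) and 2 match the known algorithms up to the $\varepsilon$. For hereditary discrepancy we do not determine the optimal exponent. For matrices it now lies between $1$ and $3/2$.

### The idea

The analysis of our first gadget resembles that of Ebrahimi, Straszak and Vishnoi [ESV], who approximate constrained subdeterminants by evaluating a multi-affine function at a random point. Their analysis rests on anti-concentration: a normalized affine function satisfies $\Pr[|f|\le c]=O(c)$. So $\log|f|$, although unbounded, is $O(1)$ at a random point, and $r$ factors cost $O(r)$.

We use the difference between a random point and a worst point as a hardness gap. Consider an $M\times M$ matrix whose columns are logarithms of affine functions. At a worst point, one column has size $\log M$. We prove an anti-concentration bound for alternating products whose constant does not depend on the number of factors. Consequently, *any* set of columns can be signed to have size $O(1)$ at a random point (Section 3).

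We then build a Label Cover instance that supplies the evaluation points (Sections 4 and 5). A satisfying assignment steers every evaluation to a worst point. If the formula is far from satisfiable, every labeling sees essentially random points. Section 6 runs the same reduction with a second gadget to obtain $0/1$ matrices.

## 2. Preliminaries

For a function on a finite set, put $\|f\|_{\rm av}=(\mathbb E f^2)^{1/2}$, where the expectation is uniform. The Euclidean norm is $\|\cdot\|_2$.

Let $\gamma_2(A)$ be the minimum, over factorizations $A=PQ$, of the largest row norm of $P$ times the largest column norm of $Q$. It is a norm, and it does not increase on passing to submatrices. Since $\|PQ\|_{\rm tr}\le\|P\|_F\|Q\|_F$, every $k\times p$ matrix satisfies

$$\|A\|_{\rm tr}\le\sqrt{kp}\,\gamma_2(A).\tag{1}$$

We use three published results.

**Fact A** (Feige [Fe]). Consider 3CNF formulas in which each clause has three distinct variables and each variable occurs in exactly five clauses. For some $\delta\in(0,1)$, it is NP-hard to distinguish satisfiable formulas (YES) from those in which at most a $1-\delta$ fraction of the clauses can be satisfied (NO).

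**Fact B** (Banaszczyk [Ba]; see [MNT]). If $A$ has $m$ rows, then $\operatorname{disc}A=O(\gamma_2(A)\sqrt{\log 2m})$.

**Fact C** ([LSV]). If $A$ has $k$ columns, then for each $y\in\mathbb R^k$ there is $z\in\mathbb Z^k$ with $\|A(y-z)\|_\infty\le\operatorname{herdisc}A$.

A set whose integer translates cover $\mathbb R^k$ has volume at least 1. So Fact C implies

$$\operatorname{herdisc}A\ge\operatorname{vol}\{x:\|Ax\|_\infty\le1\}^{-1/k}.\tag{2}$$

## 3. A gadget from anti-concentration

Let $\Omega=\mathbb F_2^\ell$ and $M=2^\ell$, where $\ell\ge1$.

A **gadget of strength $\beta$** is a matrix $K\in\mathbb Z^{\Omega\times\Omega}$ together with a subgroup $W\le\Omega$, such that the principal submatrix on each coset of $W$ is $\beta$ times an orthogonal matrix. The gadget is **$\rho$-balanced** if every $J\subseteq\Omega$ has a signing $x\in\{\pm1\}^J$ with $\|Kx\|_{\rm av}\le\rho$. Vectors on $J$ are always extended by zero.

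**Lemma 3 (anti-concentration).** Let $a_1<b_1<\dots<a_r<b_r$ be integers in $[1,M]$, and put

$$R(\tau)=\prod_{i=1}^r\frac{\tau-a_i}{\tau-b_i}.$$

If $\tau$ is uniform on $\{\frac12,\frac32,\dots,M-\frac12\}$, then for every $c\in(0,1)$,

$$\Pr[\,|R(\tau)|\le c\,]\le6c\qquad\text{and}\qquad\Pr[\,|1/R(\tau)|\le c\,]\le6c.$$

The level-set computation in the proof is the classical one of Boole and of Stein and Weiss [SW].

*Proof.* We may assume $r\ge1$ and $c\le1/6$. Put $b_0=-\infty$. On $(b_{i-1},b_i)$, the function $R$ starts from $+\infty$ (from $1$ if $i=1$), vanishes at $a_i$, and tends to $-\infty$. On $(b_r,\infty)$ it exceeds 1.

For $|\lambda|<1$, the equation $R=\lambda$ therefore has a root $\tau_i(\lambda)$ in each interval $(b_{i-1},b_i)$. These are all of its roots, because $\prod(\tau-a_i)-\lambda\prod(\tau-b_i)$ has degree $r$. By Vieta's formula,

$$\sum_i\tau_i(\lambda)=\sum_ia_i-\frac{\lambda}{1-\lambda}\sum_i(b_i-a_i).$$

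Hence $\{|R|\le c\}$ is the union of the intervals $[\tau_i(c),\tau_i(-c)]$, and their total length is

$$\frac{2c}{1-c^2}\sum_i(b_i-a_i)\le3cM.$$

Each of these intervals contains an integer, namely $a_i$. An interval of length $h$ that contains an integer contains at most $2h$ points of $\mathbb Z+\frac12$. This gives the first bound. The second follows by applying the same count after the reflection $\tau\mapsto-\tau$. ∎

**Lemma 4.** For every $\ell$, one can construct in time $\operatorname{poly}(M)$ a $\rho$-balanced gadget of strength $\beta$ with $\beta/\rho\ge(\ln M)/9$.

*Proof.* Identify $\Omega$ with $\{1,\dots,M\}$ in any way, and put

$$K_0(i,y)=\ln\frac{M}{|i-\frac12-y|}.$$

Given $J$, list its elements as $a_1<b_1<\dots<a_r<b_r$, followed by one further element $y$ if $|J|$ is odd. Give the $a_i$ the sign $-1$ and the other elements the sign $+1$. With $\tau=i-\frac12$,

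$$(K_0x)(i)=\ln|R(\tau)|-\ln\frac{|\tau-y|}{M},$$

where the last term is absent if $|J|$ is even.

As in [ESV], anti-concentration gives exponential tails for the logarithm. By Lemma 3, the first term exceeds $s$ in absolute value with probability at most $12e^{-s}$. Its second moment is thus at most 24. For the second term, we have $|\tau-y|/M\le1$ and $\Pr[|\tau-y|/M\le c]\le4c$, so its second moment is at most 8. Hence $\|K_0x\|_{\rm av}\le8$.

Let $K(i,y)$ be an integer within 1 of $MK_0(i,y)$ that depends only on $i-y$. Then $K$ is $9M$-balanced. With $W=\{0\}$, its strength is at least $M\ln(2M)-1\ge M\ln M$. ∎

## 4. A game that supplies random points

A **game** consists of a simple biregular bipartite graph $(U,V,E)$, a label set $\Sigma$, and a map $\pi_{uv}$ from $\Sigma$ to an answer set for each $uv\in E$. Its left and right degrees are $D_L$ and $D_R$.

For $f:U\times\Sigma\to[0,\infty)$, define

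$$\bar f(u)=\sum_af(u,a),\qquad (Gf)(v,b)=\mathop{\mathbb E}_{u\sim v}\sum_{a:\,\pi_{uv}(a)=b}f(u,a),\qquad \|Gf\|^2=\mathop{\mathbb E}_v\sum_b(Gf)(v,b)^2.$$

Call the game **$\theta$-sound** if $\|Gf\|^2\le\theta\|\bar f\|_{\rm av}^2$ for all $f\ge0$. This notion and its behavior under products come from Dinur and Steurer [DS]. We include the proofs.

### The base game

Take a formula with $n$ clauses as in Fact A. Let $U_0$ be the set of clauses. A label of a clause is one of its seven satisfying assignments. Form a loopless multigraph on $U_0$ as follows.

1. For each variable and each pair of clauses containing it, add $n$ parallel *test edges*. Every degree is now $12n$.
2. Add two copies of the complete graph.
3. Add copies of an $n$-cycle until the degree is a power of two, $D_0<28n$.

Let $V_0$ be the edge set of this multigraph, so $|V_0|\le14n^2$. The game $G_0$ is played on the vertex–edge incidence graph, which is simple and has degrees $D_0$ and $2$. If $v$ is a test edge, then $\pi_{uv}(a)\in\mathbb F_2$ is the value that $a$ gives to the tested variable. Otherwise $\pi_{uv}(a)=0$.

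The product game $G_0^{\otimes t}$ has $t$-tuples as vertices, labels and answers. Its adjacency relation and its maps are defined coordinatewise.

**Lemma 5.** Let $\theta=1-\delta/112$. In the NO case, $G_0^{\otimes t}$ is $\theta^t$-sound for every $t$.

*Proof.* First let $t=1$. Fix $F=\bar f$, with mean $\mu$ and variance $\sigma^2$. Since $\|G_0f\|^2$ is convex in $f$, we may assume that each $u$ puts all its mass on one label.

The difference $\|F\|_{\rm av}^2-\|G_0f\|^2$ is then an average over $v=\{u,u'\}\in V_0$. The term for $v$ is $\frac14(F(u)-F(u'))^2$ if the two answers agree, and $\frac14(F(u)^2+F(u')^2)$ otherwise. The terms from the two complete graphs sum to $\frac14\cdot2n^2\sigma^2$.

Let $Y$ be the set of clauses incident with a disagreeing edge. The labels outside $Y$ are consistent, so $|Y|\ge\delta n$. Each clause in $Y$ meets at least $n$ disagreeing edges. Since $F^2\ge\mu^2/2-(F-\mu)^2$, the terms from the disagreeing edges sum to at least $\frac14n^2(\delta\mu^2/2-\sigma^2)$. Thus

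$$\|F\|_{\rm av}^2-\|G_0f\|^2\ge\frac{\sigma^2+\delta\mu^2/2}{56}\ge\frac{\delta}{112}\|F\|_{\rm av}^2.$$

Now suppose that $G$ is $\theta$-sound and $G'$ is $\theta'$-sound. Given $f\ge0$ on the product, put $f_u(u',a')=\sum_af(u,a,u',a')$. Apply the soundness of $G$ to $(I\otimes G')f$ for each fixed $(v',b')$, and then apply the soundness of $G'$ for each $u$. This gives

$$\|(G\otimes G')f\|^2\le\theta\,\mathbb E_u\|G'f_u\|^2\le\theta\theta'\|\bar f\|_{\rm av}^2.$$

Induction on $t$ finishes the proof. ∎

### Hashing the answers

**Lemma 6.** Given the formula and $\ell$, one can construct in time $n^{O(\ell)}$ a game with answer set $\Omega$ and the following properties. Its degrees are powers of two, $D_R\ge M^3$, and $|U||\Sigma|\le D_L$. In addition:

- **(Y)** In the YES case, there are points $\omega_v\in\Omega$ and, for each $u$, labels $a_u^g$ $(g\in\Omega)$ such that $\pi_{uv}(a_u^g)=\omega_v+g$ on every edge.
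- **(N)** In the NO case, let $S\subseteq U$ and $T\subseteq V$, let $a_u$ $(u\in S)$ be any labels, and let $\phi_v:\Omega\to[0,\infty)$ be functions of mean at most 1. Then

$$\sum_{uv\in E,\ u\in S,\ v\in T}\phi_v(\pi_{uv}(a_u))\le D_L|S|+\sqrt{D_LD_R|S||T|/M}.$$

*Proof.* Choose $t=O(\ell)$ with $\theta^t\le M^{-3}$. Since $\theta>1/2$, we have $t\ge3\ell$. Identify $\mathbb F_2^t$ with the field $\mathbb F_{2^t}$, and fix a linear surjection $\operatorname{pr}:\mathbb F_2^t\to\Omega$. Starting from $G_0^{\otimes t}$, put

$$U=U_0^t,\qquad V=V_0^t\times\mathbb F_{2^t},\qquad\Sigma=[7]^t\times\Omega.$$

Join $u$ to $(v_0,z)$ whenever $u\sim v_0$, and define

$$\pi_{u,(v_0,z)}(a,g)=\operatorname{pr}\big(z\cdot\pi_{uv_0}(a)\big)+g.$$

Then $D_R=2^t\ge M^3$ and $D_L=(2D_0)^t\ge(14n)^t\ge|U||\Sigma|$. A satisfying assignment gives (Y).

For (N) we use the collision argument of the leftover hash lemma [ILL]. Let $\nu_v(\omega)$ count the neighbors $u\in S$ of $v$ whose answer is $\omega$. Put $\nu_v=\sum_\omega\nu_v(\omega)$ and

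$$\mathcal E_v=\sum_\omega\big(\nu_v(\omega)-\nu_v/M\big)^2=\sum_\omega\nu_v(\omega)^2-\nu_v^2/M.$$

Fix $v_0$. Two neighbors with different answers in $G_0^{\otimes t}$ collide for exactly a $1/M$ fraction of the values of $z$. So $\mathbb E_z\,\mathcal E_{(v_0,z)}$ is at most the number of ordered pairs of neighbors in $S$ with equal answers in $G_0^{\otimes t}$.

That number is $D_R^2\sum_b(G_0^{\otimes t}f)(v_0,b)^2$, where $f$ is the indicator of the first components of the labels on $S$. By Lemma 5 and the identity $|V|D_R=|U|D_L$,

$$\sum_v\mathcal E_v\le|V|D_R^2\,\theta^t\,|S|/|U|\le M^{-3}D_LD_R|S|.$$

The sum in (N) equals $\sum_{v\in T}\sum_\omega\nu_v(\omega)\phi_v(\omega)$. Replacing $\nu_v(\omega)$ by $\nu_v/M$ gives at most $D_L|S|$. Since $\sum_\omega\phi_v(\omega)^2\le M^2$, Cauchy–Schwarz bounds the error by $(M^2|T|\sum_v\mathcal E_v)^{1/2}$. This proves (N). ∎

Property (N) is a statement about averages, whereas discrepancy requires control of every row. The next lemma provides this control outside a sparse set of edges.

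**Lemma 7.** In the NO case, let $\phi_v\ge0$ $(v\in V)$ have mean at most 1. There is a set $E'\subseteq E$ such that each $v$ meets at most $D_R/M$ edges of $E'$, and

$$\sum_{v:\,uv\in E\setminus E'}\phi_v(\pi_{uv}(a))\le2D_L\qquad\text{for all }u\in U,\ a\in\Sigma.$$

*Proof.* For $T\subseteq V$, let $S(T)$ be the set of $u$ that have a label $a$ with

$$\sum_{v\in T,\ v\sim u}\phi_v(\pi_{uv}(a))>2D_L.$$

Applying (N) to these labels gives $D_L|S(T)|\le D_R|T|/M$. So if $T$ is nonempty, some $v\in T$ has at most $D_R/M$ neighbors in $S(T)$.

Start with $T=V$. Choose such a $v$, put its edges to $S(T)$ into $E'$, and delete $v$ from $T$. Repeat until $T$ is empty.

Given $u$, let $T_u$ be the first set in this process with $u\notin S(T_u)$. Every edge from $u$ to $V\setminus T_u$ lies in $E'$. The definition of $S(T_u)$ now gives the claimed bound. ∎

## 5. The reduction

Fix a gadget $K$ of strength $\beta$ and the game of Lemma 6. Put $\Delta=\sqrt{D_LD_R}$. Hadamard matrices exist in every order that is a power of two.

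### A family of sign vectors

Let $m_0=|U||\Sigma|D_L$, and let $q$ be the least power of two with $2^q\ge m_0$. Then $q<2\log_2m_0\le4\log_2D_L\le D_L$, so $q$ divides $D_L$. Let $H'$ be a Hadamard matrix of order $D_L/q$, and put

$$\mathcal S=\{\sigma\otimes h:\ \sigma\in\{\pm1\}^q,\ h\text{ a row of }H'\}\subseteq\{\pm1\}^{D_L}.$$

This family is closed under negation, and it contains the rows of a Hadamard matrix of order $D_L$.

Let $Q=\{z\in\mathbb R^{D_L}:|\langle s,z\rangle|\le1\text{ for all }s\in\mathcal S\}$. View $z$ as a $q\times(D_L/q)$ array. Then $z\in Q$ exactly when every column of $zH'^{\top}$ has $\ell_1$-norm at most 1. Hence

$$\operatorname{vol}(Q)^{1/D_L}=\frac{(2^q/q!)^{1/q}}{\sqrt{D_L/q}}\le\frac{2e}{\sqrt{qD_L}}.\tag{3}$$

### The matrix

For each $u$, index the coordinates of the vectors $s\in\mathcal S$ by the neighbors of $u$. For each $v$, fix a Hadamard matrix $H^v$ of order $D_R$ whose rows are indexed by the neighbors of $v$.

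The matrix $B$ has rows $(u,a,s)\in U\times\Sigma\times\mathcal S$ and columns $(v,j,y)\in V\times[D_R]\times\Omega$. Its entries are

$$B_{(u,a,s),(v,j,y)}=\begin{cases}s_v\,H^v_{uj}\,K(\pi_{uv}(a),y)&\text{if }uv\in E,\\0&\text{otherwise.}\end{cases}\tag{4}$$

It has at most $m_02^q\le4^q$ rows. Since $2^q\le m_0^2$, it can be built in time $n^{O(\ell)}$. The $M$ columns with the same $(v,j)$ form a **group**.

**Lemma 8 (completeness).** In the YES case, with $k=|E||W|$,

$$\operatorname{maxdet}_kB\ge(\beta\Delta)^k\qquad\text{and}\qquad\operatorname{herdisc}B\ge\frac{\beta\Delta\sqrt q}{2e}.$$

*Proof.* Keep the $k$ columns $(v,j,\omega_v+g)$ with $g\in W$. For a vector $x$ on these columns, and for $uv\in E$ and $g\in W$, define

$$(\Phi x)(uv,g)=\sum_j\sum_{g'\in W}H^v_{uj}\,K(\omega_v+g,\omega_v+g')\,x(v,j,\omega_v+g').$$

The $k\times k$ matrix $\Phi$ is block diagonal. Its block at $v$ is the tensor product of $H^v$ with the submatrix of $K$ on $\omega_v+W$. So $\Phi$ is $\beta\sqrt{D_R}$ times an orthogonal matrix. By (Y),

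$$(Bx)_{(u,a_u^g,s)}=\sum_{v\sim u}s_v\,(\Phi x)(uv,g).$$

Let $g$ range over $W$, and let $s$ range over the rows of a Hadamard matrix. This gives a $k\times k$ submatrix of $B$ that is $\beta\Delta$ times an orthogonal matrix, proving the first claim.

If $\|Bx\|_\infty\le1$, then $\Phi x$ lies in a product of $|U||W|$ copies of $Q$. The second claim follows from (2) and (3). ∎

Let $X$ be a matrix whose rows are indexed by the columns of $B$. Call $X$ **$\rho$-admissible** if it satisfies two conditions.

- Each column of $X$ is supported in one group, and so can be viewed as a vector $x\in\mathbb R^\Omega$.
- For each group, the columns supported in it satisfy $\sum_x\|Kx\|_{\rm av}^2\le\rho^2$.

**Lemma 9 (soundness).** In the NO case, $\gamma_2(BX)\le3\rho\Delta$ for every $\rho$-admissible $X$.

*Proof.* For a column $x$ of $X$ in group $(v,j)$, write $f_x=Kx$. The entry of $BX$ in row $(u,a,s)$ and column $x$ is $s_vH^v_{uj}f_x(\pi_{uv}(a))$ if $uv\in E$, and zero otherwise. Put

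$$\phi_v=\frac1{\rho^2D_R}\sum_{x\text{ at }v}f_x^2.$$

There are $D_R$ groups at $v$, so $\phi_v$ has mean at most 1. Take $E'$ from Lemma 7. Write $BX=C_1+C_2$, where $C_1$ keeps the entries with $uv\in E\setminus E'$ and $C_2$ keeps those with $uv\in E'$.

Row $(u,a,s)$ of $C_1$ has squared norm

$$\rho^2D_R\sum_{v:\,uv\in E\setminus E'}\phi_v(\pi_{uv}(a))\le2\rho^2\Delta^2.$$

Thus $\gamma_2(C_1)\le\sqrt2\,\rho\Delta$.

We factor $C_2$ through $\mathbb R^{E'\times\Omega}$. To row $(u,a,s)$ and to a column $x$ in group $(v,j)$, assign respectively the vectors

$$\sum_{v':\,uv'\in E'}s_{v'}\,e_{(uv',\,\pi_{uv'}(a))}\qquad\text{and}\qquad\sum_{u':\,u'v\in E'}\ \sum_\omega H^v_{u'j}\,f_x(\omega)\,e_{(u'v,\,\omega)}.$$

Their inner product is the corresponding entry of $C_2$. Their squared norms are at most $D_L$ and $(D_R/M)\cdot M\rho^2$. Thus $\gamma_2(C_2)\le\rho\Delta$, and the triangle inequality finishes the proof. ∎

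**Corollary 10.** In the NO case, if $K$ is $\rho$-balanced, then $\operatorname{herdisc}B=O(\rho\Delta\sqrt q)$.

*Proof.* Let $J$ be a set of columns. In each group that meets $J$, choose a signing $x$ of its part of $J$ with $\|Kx\|_{\rm av}\le\rho$. These signings are the columns of a $\rho$-admissible matrix $X$. By Lemma 9 and Fact B, there is a sign vector $z$ with $\|BXz\|_\infty=O(\rho\Delta\sqrt q)$. The vector $Xz$ is a signing of $J$. ∎

With the gadget of Lemma 4, Lemma 8 and Corollary 10 give a gap of $\Omega(\beta/\rho)=\Omega(\ell)$ for the hereditary discrepancy of integer matrices.

## 6. Set systems and the determinant lower bound

### A gadget with entries $0,\pm1$

**Lemma 11.** Let $d=2^r-1$ with $r\ge1$, and let $\ell=3d$. One can construct in time $\operatorname{poly}(M)$ a gadget with entries in $\{0,\pm1\}$ and strength $\beta=2^d$ whose eigenvectors are the characters of $\Omega$. Its eigenvalues can be ordered so that

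$$|\lambda_i|\le\frac{wM}{i},\qquad\text{where }w=\frac{4\beta}{d+1}\ge1.$$

*Proof.* Split $x\in\mathbb F_2^d$ into blocks $x^{(0)},\dots,x^{(r-1)}$, where block $i$ has length $2^i$. Let $A_x$ be a $d\times d$ block diagonal matrix over $\mathbb F_2$ with these block sizes. Its diagonal entries are $1+x_j$, its superdiagonal entries within each block are $1$, and all its other entries are $0$.

Block $i$ is invertible if $x^{(i)}=0$. Otherwise its kernel has dimension exactly one, because deleting its first column and last row leaves a unitriangular matrix. Therefore

$$\psi(x):=\frac1{|\ker A_x|}=\prod_i\frac{1+\mathbf 1[x^{(i)}=0]}2.$$

On $\Omega=(\mathbb F_2^d)^3$, define

$$\kappa(x,y,z)=\psi(x)\sum_{\eta:\,A_x\eta=y}(-1)^{z\cdot\eta},\qquad K(\omega,\omega')=\kappa(\omega+\omega').$$

The sum is empty or runs over a coset of $\ker A_x$. So $\kappa$ takes values in $\{0,\pm1\}$. Summing first over $z$ gives

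$$\sum_{y,z}\kappa(x,y,z)(-1)^{\xi\cdot y+\eta\cdot z}=2^d\psi(x)(-1)^{\xi\cdot A_x\eta}.\tag{5}$$

Take $W=\{(0,y,z)\}$. By (5) with $x=0$, the submatrix of $K$ on each coset of $W$ is symmetric with eigenvalues $\pm2^d$. So the strength is $2^d$.

The exponent $\xi\cdot A_x\eta$ is affine in $x$. By (5), the absolute values of the eigenvalues of $K$ are therefore the numbers $2^d\hat\psi(\chi)$ for $\chi\in\mathbb F_2^d$, each repeated $4^d$ times. Here

$$\hat\psi(\chi)=\sum_x\psi(x)(-1)^{\chi\cdot x}=\prod_i\frac{1+2^{2^i}\mathbf 1[\chi^{(i)}=0]}2.$$

Define the *type* of $\chi$ to be the total length $j$ of its nonzero blocks. The type determines which blocks are nonzero, so at most $2^j$ vectors have type $j$. Since $\prod_{i\ge0}(1+2^{-2^i})=2$, each such vector satisfies $\hat\psi(\chi)\le2^{1-r}2^{d-j}$.

Order the eigenvalues by increasing type. An eigenvalue of type $j$ has index $i\le4^d2^{j+1}$ and absolute value at most $2^{1-r}4^d2^{-j}$. Hence $i|\lambda_i|\le2^{2-r}16^d=wM$. ∎

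The next lemma is a spectral partial-coloring argument in the style of Larsen [La].

**Lemma 12.** Let $K$ be the gadget of Lemma 11.

1. For each $J\subseteq\Omega$ of size $p\ge1$, there is a subspace $L_J\subseteq\mathbb R^J$ of dimension at least $p/2$ on which $\|Kx\|_{\rm av}^2\le32w^2\|x\|_2^2/p$.
2. $K$ is $\rho$-balanced with $\rho=w\sqrt{128(\ell+1)}$.

*Proof.* (1) Let $K'$ be the part of the spectral expansion of $K$ with indices $i>p/4$. The unit eigenvectors have entries $\pm M^{-1/2}$, so

$$\|K'_J\|_F^2=\frac pM\sum_{i>p/4}\lambda_i^2\le8w^2M.$$

Let $L_J$ consist of the vectors in $\mathbb R^J$ orthogonal both to the first $\lfloor p/4\rfloor$ eigenvectors of $K$ and to the top $\lfloor p/4\rfloor$ right singular vectors of $K'_J$. For $x\in L_J$ we have $Kx=K'x$ and $\|K'x\|_2^2\le(32w^2M/p)\|x\|_2^2$. Dividing by $M$ gives the claim.

(2) Start at $x=0\in[-1,1]^J$. Let $J'$ be the set of coordinates with $|x_j|<1$. Write $x$ as a convex combination of the vertices of $(x+L_{J'})\cap[-1,1]^J$, and move to a random vertex with these probabilities. At least $\dim L_{J'}\ge|J'|/2$ further coordinates become $\pm1$. So we reach a signing after at most $\ell+1$ steps.

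Each step $h$ has $\|h\|_2^2\le4|J'|$, and hence $\|Kh\|_{\rm av}^2\le128w^2$. The steps are martingale differences. The final signing therefore satisfies $\mathbb E\|Kx\|_{\rm av}^2\le128w^2(\ell+1)$. ∎

### Removing the signs

Build $B$ from this gadget. Let $|B|$ be its entrywise absolute value, and put $B^+=(B+|B|)/2$. Then $B^+$ is a $0/1$ matrix.

**Proposition 13.** Let $k=|E||W|$.

- In the YES case, $\operatorname{herdisc}B^+\ge\beta\Delta\sqrt q/(4e)$ and $\operatorname{maxdet}_kB^+\ge(\beta\Delta/2)^k$.
- In the NO case, $\operatorname{herdisc}B^+=O(w\sqrt\ell\,\Delta\sqrt q)$ and $\operatorname{detlb}B^+\le68w\Delta$.

*Proof.* Row $(u,a,s)$ of $B$ is the difference of rows $(u,a,s)$ and $(u,a,-s)$ of $B^+$. Thus $\operatorname{herdisc}B\le2\operatorname{herdisc}B^+$. By multilinearity of the determinant, also $\operatorname{maxdet}_kB\le2^k\operatorname{maxdet}_kB^+$. The YES case now follows from Lemma 8.

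In the NO case, let $X$ be $\rho$-admissible, with $\rho\ge1$ and with entries in $[-1,1]$. For a column $x$ at $v$, the entry of $|B|X$ in row $(u,a,s)$ is $(|K|x)(\pi_{uv}(a))$ if $uv\in E$, and zero otherwise. So $|B|X$ factors through $\mathbb R^{V\times\Omega}$, with row vectors of norm $\sqrt{D_L}$ and column vectors of norm $\|\,|K|x\,\|_2\le M^{3/2}\le\sqrt{D_R}$. Together with Lemma 9, this gives

$$\gamma_2(B^+X)\le(3\rho\Delta+\Delta)/2\le2\rho\Delta.\tag{6}$$

The proof of Corollary 10, using (6) and Lemma 12(2), now gives the bound on $\operatorname{herdisc}B^+$.

It remains to bound $\Lambda=\operatorname{detlb}B^+$, which we may assume is positive. Let $Z$ be an $h\times h$ submatrix with column set $J$ and $|\det Z|=\Lambda^h$. In each group that meets $J$, take an orthonormal basis of the subspace from Lemma 12(1). These vectors form a $6w$-admissible matrix $X$, supported on $J$, with $p\ge h/2$ orthonormal columns. By (6), $\gamma_2(ZX)\le12w\Delta$.

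By interlacing, the product of the $p$ smallest singular values of $Z$ is at most the product of the singular values of $ZX$. By the AM–GM inequality and (1), that product is at most

$$\big(\sqrt{h/p}\cdot12w\Delta\big)^p\le(17w\Delta)^p.$$

The product of the other $h-p$ singular values is the operator norm of the matrix of $(h-p)\times(h-p)$ minors of $Z$. This matrix has order at most $2^h\le4^p$, and its entries have absolute value at most $\Lambda^{h-p}$. Therefore

$$\Lambda^h\le4^p\Lambda^{h-p}(17w\Delta)^p,$$

which gives $\Lambda\le68w\Delta$. ∎

### Proof of Theorem 1

For every $\ell$ of the form $3(2^r-1)$, we have reductions from Fact A that run in time $n^{O(\ell)}$ and have explicit thresholds. Since $\beta/w=(d+1)/4$ in Proposition 13, their gaps are

- $\Omega(\ell)$ for herdisc of integer matrices;
- $\Omega(\sqrt\ell)$ for herdisc of $0/1$ matrices;
- $\Omega(\ell)$ for detlb of $0/1$ matrices.

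The implied constants are absolute. Taking $\ell$ to be a large constant proves NP-hardness for every constant factor.

For (a)–(c), take $\ell=\Theta(\log^Cn)$ with $C>1/\varepsilon$. The reductions then run in quasi-polynomial time, and $\log N=O(\ell^{1+1/C})$. So $\ell/(\log N)^{1-\varepsilon}\to\infty$, and each of the stated approximations would put NP in QP. ∎

## 7. Largest minors: proof of Theorem 2

Proposition 13 gives a gap of $(\Omega(\ell))^k$ for $\operatorname{maxdet}_k$, with $k$ known. Taking $\ell$ to be a large constant proves the first claim.

For the second claim, apply construction (4) directly to the game $G=G_0^{\otimes t}$, without hashing. Let $K$ be the identity matrix on $\mathbb F_2^t$, and let $\mathcal S$ be the set of rows of a Hadamard matrix of order $D_L=D_0^t$. Put $k=|E|=(nD_0)^t$ and $\Delta=\sqrt{D_LD_R}$. In the YES case, the proof of Lemma 8 with $W=\{0\}$ gives $\operatorname{maxdet}_kB\ge\Delta^k$.

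In the NO case, let $Z$ be any $k\times k$ submatrix. Let $D_Lx(u,a)$ be the number of its rows of the form $(u,a,\cdot)$, and let $D_Ry(v,b)$ be the number of its columns of the form $(v,\cdot,b)$. Put $\bar x(u)=\sum_ax(u,a)$ and $\bar y(v)=\sum_by(v,b)$. Both functions have mean 1.

Call a vertex *heavy* if its value of $\bar x$ or $\bar y$ exceeds $L=\theta^{-t/4}$, and *light* otherwise. Write $Z=Z_1+Z_2$, where $Z_1$ keeps the entries for which both $u$ and $v$ are light.

**The light part.** Let $x',y'$ be the restrictions of $x,y$ to the light vertices. Then $\|\bar x'\|_{\rm av}^2\le L$ and $\|\bar y'\|_{\rm av}^2\le L$. By Cauchy–Schwarz and Lemma 5,

$$\|Z_1\|_F^2=k\Delta^2\,\mathbb E_v\sum_b(Gx')(v,b)\,y'(v,b)\le k\Delta^2\theta^{t/2}L.$$

Hence $\|Z_1\|_{\rm tr}\le\sqrt k\,\|Z_1\|_F\le k\Delta\theta^{t/8}$.

**The heavy part.** The block of $Z$ belonging to one edge $uv$ has $\gamma_2\le1$. By (1), its trace norm is at most $\Delta\sqrt{\bar x(u)\bar y(v)}$.

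Let $(\mathcal Af)(v)=\mathbb E_{u\sim v}f(u)$ be the averaging operator, and let $\mathcal A^*$ be its adjoint. Let $f$ and $g$ be the restrictions of $\sqrt{\bar x}$ and $\sqrt{\bar y}$ to the heavy vertices. Summing over the edges with a heavy endpoint gives

$$\|Z_2\|_{\rm tr}\le k\Delta\big(\|\mathcal Af\|_{\rm av}+\|\mathcal A^*g\|_{\rm av}\big).$$

Both $f$ and $g$ have norm at most 1, and each is supported on at most a $1/L$ fraction of its side.

We have $\mathcal A=\mathcal A_0^{\otimes t}$. The complete graphs in the base game give $\|F\|_{\rm av}^2-\|\mathcal A_0F\|_{\rm av}^2\ge\operatorname{Var}(F)/28$ for every real function $F$. So $\mathcal A_0$ and its adjoint have norm at most $\sqrt\theta$ on functions of mean zero.

Let $P$ be the orthogonal projection onto the span of the functions that depend on at most $p$ of the $t$ coordinates. Then $\|\mathcal A(I-P)\|\le\theta^{(p+1)/2}$ and $\operatorname{rank}P\le(14tn^2)^p$. By symmetry, $P$ has constant diagonal, so its entries have absolute value at most $\operatorname{rank}(P)/|U|$. It follows that

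$$\|Pf\|_{\rm av}^2\le\operatorname{rank}(P)\,(\mathbb E|f|)^2\le\operatorname{rank}(P)/L.$$

Choose the largest $p\ge0$ with $(14tn^2)^p\le\sqrt L$. Then $p+1=\Omega(t/\log(tn))$, and

$$\|\mathcal Af\|_{\rm av}\le\theta^{(p+1)/2}+L^{-1/4}.$$

The same argument gives the same bound for $\|\mathcal A^*g\|_{\rm av}$.

**Conclusion.** By the AM–GM inequality,

$$|\det Z|^{1/k}\le\|Z\|_{\rm tr}/k\le5\Delta\cdot2^{-\Omega(t/\log(tn))}.$$

Take $t=\lceil\log^Cn\rceil$ with $C>\max(2,2/\varepsilon)$. The reduction runs in quasi-polynomial time, and $\log k=\Theta(\log^{C+1}n)$. The gap is $2^{k\cdot\Omega(\log^{C-1}n)}$, which exceeds $2^{k(\log k)^{1-\varepsilon}}$ for large $n$. ∎
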